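\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\bP}{\mathbb P}
\newcommand{\fb}{\mathfrak b}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\lc}{\lesssim}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Stein--Tomas estimates and affine curvature]{Stein--Tomas estimates for submanifolds with nonvanishing affine curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

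\begin{abstract}
We prove an $L^2$ Fourier restriction theorem for every smooth $n$-dimensional submanifold of $\R^{n+m}$ with nonvanishing affine curvature. The extension operator maps $L^2$ to $L^q$ for $q>2+8m/n$. Knapp's example requires $q\ge 2+4m/n$, while Fourier decay gives only $q\ge 2+4m^2/n$ in this generality. The same range is obtained for oscillatory integral operators of Carleson--Sj\"olin--H\"ormander type. For quadratic manifolds we show that the curvature condition is necessary and sufficient for a range of scale invariant Strichartz estimates.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

{\bf Fourier restriction.} Let $\Sigma$ be a smooth $n$-dimensional submanifold of $\R^d$, of codimension $m=d-n\ge1$. Let $\sigma\neq0$ be a nonnegative, smooth, compactly supported measure on $\Sigma$. We ask for which $q$ one has
\begin{equation}\label{restr}
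\int|\widehat f|^2\,d\sigma\le C\|f\|_{L^{q'}(\R^d)}^2 .
\end{equation}
By Knapp's example it is necessary that $q\ge 2+4m/n$. For hypersurfaces with nonvanishing Gaussian curvature this is sufficient, by the theorem of Tomas \cite{To} and Stein \cite{St}.

The general extensions of that theorem rest on Fourier decay. If $\widehat\sigma(z)=O(|z|^{-b})$, then \eqref{restr} holds for $q\ge 2+2m/b$. This is due to Greenleaf \cite{Gl}. It was extended to arbitrary measures by Mockenhaupt \cite{Mo2} and Mitsis \cite{Mi}, and at the endpoint by Bak and Seeger \cite{BS}. For arbitrary measures it cannot be improved \cite{FHR}. For submanifolds of high codimension, however, it can be far from the truth, because $b$ is decided by the worst normal direction. The optimal rate $b=n/2$ requires every nonzero normal component of the second fundamental form to be nonsingular, which is possible only if $m=O(\log n)$ \cite{ALP}.

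There is a much weaker curvature condition which involves all normal directions at once. Let $\Sym_n$ be the space of real symmetric $n\times n$ matrices with the Hilbert--Schmidt norm. For a linear map $Q$ from an $m$-dimensional Euclidean space to $\Sym_n$, with operator norm $\|Q\|$, set
\[
\ka(Q)=\inf\big\{\|g^{\rm t}Q(h\,\cdot)g\|:\ |\det g|=|\det h|=1\big\}.
\]
We call $Q$ {\it semistable} if $\ka(Q)>0$. Equivalently, some homogeneous $SL_n\times SL_m$-invariant polynomial of positive degree is nonzero at $Q$ (see \cite{RS}, \cite{Gr1}). In particular the condition is open, and $\ka$ is bounded below on compact sets of semistable maps.

If $\Gamma$ parametrizes $\Sigma$, the second fundamental form at $\Gamma(\xi)$ is the map $u\mapsto\nabla^2\langle u,\Gamma\rangle(\xi)$, defined on the normal space. For $m=1$ it is semistable exactly when the Gaussian curvature is nonzero. For $m\le n(n+1)/2$ semistability holds generically, and it means that the density of Gressman's affine measure \cite{Gr1} does not vanish. Knapp's example, applied to caps in the shape of arbitrary ellipsoids, shows that it is necessary for \eqref{restr} with $q=2+4m/n$ wherever $\sigma$ has positive density.

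Our main result is that this necessary condition alone gives \eqref{restr} with $q-2$ arbitrarily close to twice the best possible value, in every dimension and codimension.

\begin{theorem}\label{thmR}
Suppose that the second fundamental form of $\Sigma$ is semistable at each point of the support of $\sigma$. Then \eqref{restr} holds for
\[
q>2+\frac{8m}{n}.
\]
\end{theorem}

The proof is given in \S\ref{secosc}.

\medskip

\noindent{\it Remarks.} (i) It is natural to conjecture that the range is $q\ge 2+4m/n$. We do not prove this, and we do not claim that the constant $8$ is sharp.

(ii) A product of $m$ spheres of dimension $n/m$ satisfies the hypothesis and has $b=n/(2m)$. Thus in the generality of Theorem \ref{thmR} the decay method gives no more than $q\ge2+4m^2/n$, and the theorem improves on it for all $m\ge3$. It applies for instance to all small perturbations of such a product, where no product structure is left. The hypothesis also allows {\it every} normal component to be singular, as for the manifold $(\xi,\eta,\xi\times\eta)$ in $\R^9$.

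(iii) The earlier results known to us which go beyond uniform decay in higher codimension concern special classes. Christ \cite{Ch} and Mockenhaupt \cite{Mo1} treat quadratic manifolds under an integrability condition on $\det Q$; see \cite{De} for the dimensions in which such a condition can hold. Sharp results for particular quadratic manifolds are in \cite{BL}, \cite{Ob}, \cite{CMP}, \cite{DV}, and for orbits of compact groups in \cite{HHH}. Estimates of $L^p\to L^p$ type for general quadratic manifolds are in \cite{GGO}.

\medskip

\noindent{\bf Oscillatory integral operators.} Theorem \ref{thmR} is a consequence of a variable coefficient result. For $\la\ge1$ let
\[
T_\la f(z)=\int e^{i\la\vphi(z,\xi)}a(z,\xi)f(\xi)\,d\xi ,\qquad z\in\R^d,\ \xi\in\R^n,
\]
where $a\in C_c^\infty$ and $\vphi$ is smooth and real. We assume that on the support of $a$
\begin{equation}\label{rank}
\operatorname{rank}\vphi_{z\xi}=n,
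\end{equation}
and that on the $m$-dimensional space $V_{z,\xi}=\{u:u^{\rm t}\vphi_{z\xi}=0\}$ the map
\begin{equation}\label{curv}
Q_{z,\xi}(u)=\nabla^2_{\xi\xi}(u^{\rm t}\vphi_z)\quad\text{is semistable.}
\end{equation}
For $m=1$ these are the Carleson--Sj\"olin--H\"ormander conditions of \cite{St}, \cite{BS}.

\begin{theorem}\label{thmO}
If \eqref{rank} and \eqref{curv} hold and $q>2+8m/n$, then
\[
\|T_\la\|_{L^2(\R^n)\to L^q(\R^d)}\lc\la^{-d/q}.
\]
\end{theorem}

The proof, in \S\ref{secosc}, uses Fourier decay only to remove an $\eps$-loss. The main argument is an induction on scales. In each step a wave packet is assigned to several subcubes, and an incidence estimate bounds their number in terms of the ratio of the $L^2$ masses at two nearby scales. These ratios telescope. The use of incidence estimates for wave packets goes back to Bourgain \cite{Bo}. Our blocks of packets are the wave envelopes of Guth, Wang and Zhang \cite{GWZ}, and the sorting of packets is akin to the pruning in \cite{GMW}. The incidence estimate is of a type developed by Gressman \cite{Gr2}, \cite{Gr3}; a short proof is included in \S\ref{secinc}.

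\medskip

\noindent{\bf Quadratic manifolds.} In the quadratic case we obtain sharp results in mixed norms. For $A\in\Sym_n$ let $U_A$ be the Fourier multiplier operator on $\R^n$ with symbol $e^{i\langle A\xi,\xi\rangle/2}$. By a {\it Gaussian} we mean a function $G$ with $\|G\|_2=1$ and $\widehat G=ce^{-\langle\Theta\xi,\xi\rangle/2}$, where $\Theta$ is complex symmetric and $\operatorname{Re}\Theta>0$. In the following range any Strichartz inequality for the operators $U_A$ can be tested on Gaussians.

\begin{theorem}\label{thmG}
Let $q\ge2$ and $2q\le r<\infty$. For every $\sigma$-finite Borel measure $\nu$ on $\Sym_n$,
\[
\sup_{\|u\|_2=1}\int\|U_Au\|_q^r\,d\nu(A)\le C(n,q,r)\sup_{G\ {\rm Gaussian}}\int\|U_AG\|_q^r\,d\nu(A).
\]
\end{theorem}

\begin{corollary}\label{corQ}
Let $Q:\R^m\to\Sym_n$ be linear.

(i) Let $2<q\le 2+2m/n$ and $\frac{2m}r+\frac nq=\frac n2$. The inequality
\begin{equation}\label{str}
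\Big(\int_{\R^m}\|U_{Q(t)}u\|_q^r\,dt\Big)^{1/r}\le C\|u\|_2
\end{equation}
holds if and only if $Q$ is semistable. The best constant is comparable to $\ka(Q)^{-m/r}$, with implicit constants depending only on $n,m,q$.

(ii) If $Q$ is semistable and $\Sigma$ is the graph of $\xi\mapsto(\frac12\langle Q(e_k)\xi,\xi\rangle)_{k=1}^m$, then \eqref{restr} holds for $q\ge\min\{2+8m/n,\ 4+4m/n\}$.
\end{corollary}

Thus for quadratic manifolds the exponent is also within $2$ of the Knapp exponent. These two results are proved in \S\ref{secgauss}.

\section{Proof of Theorems \ref{thmR} and \ref{thmO}}\label{secosc}

Put
\[
\mu=m/n,\qquad q_*=2+8\mu .
\]
By a partition of unity we may assume that $a$ is supported in a product $X_0\times\Omega_0$ of small balls, and that \eqref{rank}, \eqref{curv} hold on the closure of the product $X_1\times\Omega_1$ of the doubled balls. Let $\cE f(z)=T_\la f(z/\la)$. Theorem \ref{thmO} asserts that $\cE:L^2\to L^q$ is bounded uniformly in $\la$. We deduce it from a local estimate.

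\begin{proposition}\label{local}
For $\eps>0$ and every cube $B$ of side $R\ge1$,
\[
\|\cE f\|_{L^{q_*}(B)}\le C_\eps R^\eps\|f\|_2 .
\]
\end{proposition}

\begin{proof}[Proof of Theorems \ref{thmR} and \ref{thmO}]
A semistable map is injective. Hence for each unit vector $u$ the first and second $\xi$-derivatives of $u^{\rm t}\vphi_z$ do not all vanish at any point. Since $X_0$ is small, van der Corput's lemma shows that the kernel of $\cE\cE^*$ is $O(|z-z'|^{-1/2})$.

Let $\|f\|_2=1$, so that $\|\cE f\|_\infty\lc1$. For $0<\alpha\lc1$ let $E=\{|\cE f|>\alpha\}$ and $F=\chi_E\,\cE f/|\cE f|$. Then $\alpha^2|E|^2\le\|\cE^*F\|_2^2$. Divide $\R^d$ into cubes $B$ of side $R=C\alpha^{-4}$ and expand $\|\sum_B\cE^*(\chi_BF)\|_2^2$. If $C$ is large, the pairs of cubes that do not touch contribute at most $\alpha^2|E|^2/2$. By Proposition \ref{local} and duality, the other pairs contribute
\[
\lc R^{2\eps}\sum_B|E\cap B|^{2/q_*'}\le R^{2\eps}|E|^{2/q_*'} .
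\]
So $|E|\lc\alpha^{-q_*(1+4\eps)}$, and Theorem \ref{thmO} follows.

For Theorem \ref{thmR} localize $\sigma$ to a coordinate patch, take $\vphi(z,\xi)=\langle z,\Gamma(\xi)\rangle$, let $\la\to\infty$ and use duality.
\end{proof}

In the proof of Proposition \ref{local} semistability enters only through the following estimate, which is proved in \S\ref{secinc}.

\begin{proposition}\label{incid}
Let $Q:\R^m\to\Sym_n$ be semistable, let $S\in\Sym_n$, and let $Z\subset\R^{2n}$ be a bounded Borel set. Put
\[
X(x,t)=\big|\{\om\in\R^n:\ (x+(S+Q(t))\om,\ \om)\in Z\}\big| .
\]
Then
\[
\iint X(x,t)^{1+2\mu}\,dx\,dt\le C(n,m)\,\ka(Q)^{-m}|Z|^{1+\mu}.\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{local}]
Fix an integer $J\ge5$. We may assume that $f$ is supported in $\Omega_0$, that $R\le\la$, and that $R$ is large in terms of $J$. Choose $L$, a power of $4$, with $L^{J+1}\le R<(4L)^{J+1}$, and set $\Lambda=L^{1/J}$.

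From now on implicit constants may depend on $J$ and on an integer $N$ which we can take as large as we please. Exponents denoted by $C$ depend only on $n$ and $m$. A cube of side $R$ is covered by $O(L^d)$ cubes of side $L^J$. As $J$ is arbitrary, it suffices to show that
\begin{equation}\label{goal}
\int_B|\cE f|^{q_*}\lc L^C\|f\|_2^{q_*}
\end{equation}
for cubes $B$ of side $L^J$. All cubes below have side $L^i\le\la/L$ with $4\le i\le J$. We only consider cubes that meet $\la X_0$, and these lie in $\la X_1$.

\smallskip
{\it Wave packets.} Fix a real $\eta\in C^\infty_c((-1,1)^n)$ with $\sum_{k\in\Z^n}\eta(\xi-k)^2=1$. Let $B$ be a cube of side $L^i$ with center $z_B$, and put $\rho=L^{i/2}\ge L^2$. Let
\[
\Phi^B(z,\xi)=\la\vphi(z/\la,\xi)-\la\vphi(z_B/\la,\xi).
\]
For $z\in B$ all $\xi$-derivatives of $\Phi^B$ are $O(\rho^2)$. For $P=(y_P,\xi_P)\in\rho\Z^n\times\rho^{-1}\Z^n$ define
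\begin{align*}
f_P(\xi)&=\rho^{n/2}\eta(\rho(\xi-\xi_P))\,e^{-i\langle y_P,\xi\rangle-i\la\vphi(z_B/\la,\xi)},\\
p_P(z)&=\Phi^B_\xi(z,\xi_P)-y_P .
\end{align*}
By Fourier series, $f=\sum c_Pf_P$ with $c_P=(2\pi)^{-n}\langle f,f_P\rangle$ and $\sum|c_P|^2=(2\pi)^{-n}\|f\|_2^2$. By duality, $\|\sum c_Pf_P\|_2^2\le(2\pi)^n\|c\|_{\ell^2}^2$ for every sequence $c$. Integration by parts gives
\begin{equation}\label{packet}
|\cE f_P(z)|\lc\rho^{-n/2}(1+|p_P(z)|/\rho)^{-N},\qquad z\in B.
\end{equation}
We say that $P$ {\it meets} $B$ if $|p_P(z)|\le\Lambda\rho$ for some $z\in B$. The number of such $P$ is bounded by a power of $L$. If $\|c\|_{\ell^2}\le1$, the other packets contribute $O(L^{-N})$ to $\cE(\sum c_Pf_P)$ on $B$. We shall expand in packets at most $J$ times, and each time supports grow by $O(L^{-2})$. So all packets that occur are supported in $\Omega_1$.

The following quantities measure how much $L^2$ mass a sequence $c$ can put into a ball of radius $\ell$. Here $\ell$ is a power of $L^{1/2}$, $K\ge1$ is a tolerance, and $B'\subset B$. For $\ell\ge\rho$ let
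\[
\cM_\ell(c,K,B')=\sup_{z\in B'}\ \sum_{|p_P(z)|\le K\ell}|c_P|^2 .
\]
For $\ell<\rho$ let
\[
\cM_\ell(c,K,B')=\sup_{z\in B'}\ \Big(\frac\ell\rho\Big)^n\sum_\tau\Big(\sum_{\xi_P\in\tau,\ |p_P(z)|\le K\rho}|c_P|\Big)^2,
\]
where $\tau$ runs over the grid of half-open cubes of side $1/\ell$. These quantities increase with $|c_P|$, $K$ and $B'$. By the Cauchy--Schwarz inequality they are $O(K^n\|c\|_{\ell^2}^2)$.

We prove the following statement by induction on $i$, for $4\le i\le J$. {\it If $B$ has side $L^i$ and $\|c\|_{\ell^2}\le1$, then}
\begin{equation}\label{hyp}
\int_B\Big|\cE\sum_Pc_Pf_P\Big|^{q_*}\lc L^C\Lambda^{Ci}\,\|c\|_{\ell^2}^2\prod_{l=-1}^{2}\cM_{\rho L^{l/2}}(c,i\Lambda,B)^\mu+L^{-N}.
\end{equation}
Since $\Lambda^J=L$, the case $i=J$ implies \eqref{goal}.

Let $i=4$, and let $\gamma$ be the maximum of $|c_P|$ over the packets that meet $B$. The left side of \eqref{hyp} is $\lc L^C\gamma^{2+8\mu}+L^{-N}$, and each of the four quantities $\cM$ is at least $L^{-n}\gamma^2$. This settles the case $i=4$.

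Now let $i\ge5$ and assume \eqref{hyp} for $i-1$. Put
\[
K=i\Lambda\le L,\qquad K'=(i-1)\Lambda,\qquad\rho'=\rho L^{-1/2},
\]
and divide $B$ into cubes $B'$ of side $L^{i-1}=\rho'^2$. Discard the packets that do not meet $B$ and those with $|c_P|\le L^{-N}$, and sort the rest dyadically. At the cost of a power of $\log L$, we may assume that $c$ is supported on a finite set $\bP$ and that $\gamma\le|c_P|\le2\gamma$ on $\bP$.

\smallskip
{\it Step 1: Sorting the packets.} Partition $\bP$ into {\it blocks} $\fb$. Two packets are in the same block if their frequencies $\xi_P$ lie in the same grid cube $\tau$ of side $L/\rho$, and their positions $y_P$ lie in the same grid cube of side $\rho L$. Then
\begin{equation}\label{block}
|p_P(z)-p_{\widetilde P}(z)|\lc\rho L\qquad\text{for } P,\widetilde P\in\fb,\ z\in B.
\end{equation}
Let $k_\fb(z)=\#\{P\in\fb:|p_P(z)|\le K\rho\}$. For $P\in\fb$ define
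\[
\beta(P,B')=\max\Big\{\frac{k_\fb(z)^2}{L^n\,\#\fb}:\ z\in B',\ |p_P(z)|\le K\rho\Big\},
\]
and set $\beta(P,B')=0$ if there is no such $z$. The nonzero values lie in $[L^{-3n},L^n]$. For dyadic $\beta>0$ let
\[
\bP_{B',\beta}=\{P\in\bP:\ \beta\le\beta(P,B')<2\beta\},
\]
and let $c^{B',\beta}$ be the restriction of $c$ to this set. We claim that
\begin{gather}
\cM_{\rho/L}(c^{B',\beta},K,B')\lc\beta\,\cM_{\rho L}(c,K,B),\label{gain}\\
\sum_{B'}\#\bP_{B',\beta}\lc\Lambda^C\beta^{-\mu}\,\#\bP .\label{loss}
\end{gather}

To see \eqref{gain}, fix $z\in B'$. Call a block {\it active} if it contains some $P\in\bP_{B',\beta}$ with $|p_P(z)|\le K\rho$. An active block satisfies $k_\fb(z)^2\le2\beta L^n\#\fb$. By \eqref{block}, all of its packets satisfy $|p_P(z)|\le K\rho L$. Since $K\le L$, there are $O(1)$ active blocks over each cube $\tau$. Hence the expression in the definition of $\cM_{\rho/L}$ is
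\[
\lc L^{-n}\gamma^2\sum_{\fb\ \rm active}k_\fb(z)^2\lc\beta\gamma^2\sum_{\fb\ \rm active}\#\fb\le\beta\,\cM_{\rho L}(c,K,B).
\]

\smallskip
{\it Step 2: Proof of \eqref{loss}.} It is enough to treat one block $\fb$. Fix a packet $(y_0,\xi_0)\in\fb$, and for $P\in\fb$ put
\[
\zeta_P=(v_P,\om_P)=\big((y_P-y_0)/\rho,\ \rho(\xi_P-\xi_0)\big)\in\Z^{2n}.
\]
Then $|\zeta_P|\lc L$. Since $L^2\le\rho$, Taylor's formula gives for $z\in B$
\begin{equation}\label{linear}
p_P(z)/\rho=x(z)+A(z)\om_P-v_P+O(1),
\end{equation}
where $x(z)=(\Phi^B_\xi(z,\xi_0)-y_0)/\rho$ and $A(z)=\rho^{-2}\Phi^B_{\xi\xi}(z,\xi_0)$.

Write $z=z_B+\rho^2u$, so that $|u|\lc1$. Let $V$, $Q$ and the derivatives of $\vphi$ be taken at $(z_B/\la,\xi_0)$, and let $t(z)$ be the orthogonal projection of $u$ to $V$. As $\rho^2/\la\le1/L$, we have
\[
\rho^{-2}\Phi^B_\xi(z,\xi_0)=u^{\rm t}\vphi_{z\xi}+O(1/L),\qquad A(z)=\nabla^2_{\xi\xi}(u^{\rm t}\vphi_z)+O(1/L).
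\]
If $k_\fb(z)>0$, then $|x(z)|\lc L$ by \eqref{linear}, and therefore $u^{\rm t}\vphi_{z\xi}=\rho^{-2}y_0+O(1/L)$. By \eqref{rank} this determines $u-t(z)$ up to $O(1/L)$. So on the set where $k_\fb>0$:
\begin{itemize}
\item[(a)] $A(z)=S+Q(t(z))+O(1/L)$ for a fixed $S\in\Sym_n$ with $\|S\|\lc1$;
\item[(b)] the value of $t(z)$ up to $O(1/L)$ determines the cube $B'\ni z$ up to $O(1)$ choices.
\end{itemize}

Let $Z$ be the union of the balls of radius $C_1K$ centered at the points $\zeta_P$, $P\in\fb$, where $C_1$ is a large constant. Then $|Z|\lc K^{2n}\#\fb$. Define $X$ as in Proposition \ref{incid}, and put $k=(\beta L^n\#\fb)^{1/2}$.

Suppose that $P\in\fb\cap\bP_{B',\beta}$. Then there is $z\in B'$ with $|p_P(z)|\le K\rho$ and $k_\fb(z)\ge k$. Consider the region
\begin{equation}\label{region}
\{(v,\om,t):\ |(v,\om)-\zeta_P|<\tfrac12,\ |t-t(z)|\le1/L\},
\end{equation}
which has measure $\approx L^{-m}$. For $(v,\om,t)$ in this region, \eqref{linear} and (a) show that
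\[
\big|v+(S+Q(t))(\om_{\widetilde P}-\om)-v_{\widetilde P}\big|\lc K
\]
for each packet $\widetilde P$ counted by $k_\fb(z)$. At most $O(K^n)$ of these packets have the same $\om_{\widetilde P}$. Hence, if $C_1$ is large,
\[
X\big(v-(S+Q(t))\om,\,t\big)\gtrsim K^{-n}k
\]
on \eqref{region}. By (b), the regions \eqref{region} for different pairs $(P,B')$ have bounded overlap, and they lie in $Z\times V$. If $W$ is the number of these pairs, Proposition \ref{incid} yields
\begin{align*}
WL^{-m}(K^{-n}k)^{2\mu}&\lc\int_V\int_ZX\big(v-(S+Q(t))\om,t\big)^{2\mu}\,dv\,d\om\,dt\\
&=\iint X^{1+2\mu}\,dx\,dt\lc(K^{2n}\#\fb)^{1+\mu}.
\end{align*}
Here we used that $\ka(Q_{z,\xi})$ is bounded below on $X_1\times\Omega_1$. Since $k^{2\mu}=\beta^\mu L^m(\#\fb)^\mu$, we get $W\lc\Lambda^C\beta^{-\mu}\#\fb$. Summing over the blocks proves \eqref{loss}.

\smallskip
{\it Step 3: Passing to the smaller cube.} Fix $B'$ and $\beta$, and write $b=c^{B',\beta}$. Expand $h_{B',\beta}=\sum b_Pf_P$ in the packets $f'_{P'}$ associated with $B'$:
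\[
h_{B',\beta}=\sum_{P'}c'_{P'}f'_{P'},\qquad\|c'\|_{\ell^2}\le\|b\|_{\ell^2}.
\]
We claim that for $\ell=\rho'L^{l/2}$, $-1\le l\le2$,
\begin{equation}\label{mono}
\cM_\ell(c',K',B')\lc\Lambda^C\cM_\ell(b,K,B')+L^{-N}.
\end{equation}
The left side is formed with the packets of $B'$, and the right side with those of $B$.

The inner product $\langle f_P,f'_{P'}\rangle$ vanishes unless $|\xi_P-\xi_{P'}|\lc1/\rho'$. Its phase is $\Phi^B(z_{B'},\xi)+\langle y_{P'}-y_P,\xi\rangle$, whose gradient at $\xi_P$ equals $p_P(z_{B'})-p_{P'}(z_{B'})$. As $z$ ranges over $B'$, the difference $p_P(z)-p_{P'}(z)$ varies by
\[
\Phi^{B'}_\xi(z,\xi_P)-\Phi^{B'}_\xi(z,\xi_{P'})=O(\rho').
\]
Integrating by parts we obtain, for all $z\in B'$,
\begin{equation}\label{inner}
|\langle f_P,f'_{P'}\rangle|\lc(\rho'/\rho)^{n/2}\big(1+|p_P(z)-p_{P'}(z)|/\rho\big)^{-N}.
\end{equation}
Fix $z\in B'$. By \eqref{inner}, the pairs with $|p_P(z)-p_{P'}(z)|>\Lambda\rho$ can be ignored at the cost of $O(L^{-N})$.

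First let $\ell\ge\rho$. As $K=K'+\Lambda$, the coefficients $c'_{P'}$ with $|p_{P'}(z)|\le K'\ell$ agree, up to $O(L^{-N})$, with those of the function $\sum_{|p_P(z)|\le K\ell}b_Pf_P$. The $L^2$ bounds for the packet expansions now give \eqref{mono}.

Otherwise $\ell\le\rho'$, and only packets with $|p_{P'}(z)|\le K'\rho'$ occur. Each value of $\xi_{P'}$ belongs to $O(K^n)$ of them, and by \eqref{inner} they satisfy
\[
|c'_{P'}|\lc(\rho'/\rho)^{n/2}\sum_{\substack{|\xi_P-\xi_{P'}|\lc1/\rho'\\|p_P(z)|\le K\rho}}|b_P|+L^{-N}.
\]
Inserting this in the definition of $\cM_\ell(c',K',B')$ gives \eqref{mono} in this case too.

\smallskip
{\it Step 4: Conclusion.} Abbreviate $\cM_\ell=\cM_\ell(c,K,B)$. The four radii in \eqref{mono} are $\rho L^{1/2}$, $\rho$, $\rho L^{-1/2}$ and $\rho/L$. For the first three we use monotonicity, and for the last one we use \eqref{gain}. The induction hypothesis then gives
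\begin{multline*}
\int_{B'}|\cE h_{B',\beta}|^{q_*}\\
\lc L^C\Lambda^{C(i-1)}\Lambda^{C'}\gamma^2\,\#\bP_{B',\beta}\,\big(\cM_{\rho L^{1/2}}\,\cM_\rho\,\cM_{\rho L^{-1/2}}\cdot\beta\cM_{\rho L}\big)^\mu+L^{-N},
\end{multline*}
where $C'$ depends only on $n,m$ and not on $C$. Sum over $B'$. By \eqref{loss} the powers of $\beta$ cancel, and $\gamma^2\#\bP\le\|c\|_{\ell^2}^2$.

The packets with $\beta(P,B')=0$ contribute $O(L^{-N})$ on $B'$, by \eqref{packet}, and there are $O(\log L)$ values of $\beta$. Powers of $\log L$ are $O(\Lambda)$. So the total loss in passing from $i-1$ to $i$ is a power of $\Lambda$ depending only on $n,m$. This proves \eqref{hyp} if $C$ was chosen large enough.
\end{proof}

\section{Proof of Proposition \ref{incid}}\label{secinc}

For $g\in GL_n(\R)$ and $S,A\in\Sym_n$ define
\[
w_{g,S}(A)=|\det g|\,\det\big(I+(g^{\rm t}(A-S)g)^2\big)^{-1/2}.
\]
Proposition \ref{incid} is a consequence of the next two statements. The first reduces integral estimates over Lagrangian planes to the weights $w_{g,S}$. The second is where semistability is used.

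\begin{proposition}\label{test}
Let $s\ge1$, $\varrho\ge1$, and let $\psi\ge0$ be an integrable Borel function on $\R^{2n}$. For $A\in\Sym_n$ put
\[
I(A)=\int\Big(\int\psi(x+A\xi,\xi)^{\frac{s+1}{2s}}\,d\xi\Big)^s\,dx .
\]
Then for every $\sigma$-finite Borel measure $\nu$ on $\Sym_n$,
\[
\int I(A)^\varrho\,d\nu(A)\le C(n,s,\varrho)\,\|\psi\|_1^{\varrho(s+1)/2}\,\sup_{g,S}\int w_{g,S}(A)^{\varrho(s-1)}\,d\nu(A).
\]
\end{proposition}

\begin{lemma}\label{jac}
If $Q:\R^m\to\Sym_n$ is semistable, then
\[
\sup_{g,S}\int_{\R^m}w_{g,S}(Q(t))^{2\mu}\,dt\le C(n,m)\,\ka(Q)^{-m}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{incid}]
After a shear of $Z$ we may assume that $S=0$. Apply Proposition \ref{test} with $\psi=\chi_Z$, $s=1+2\mu$, $\varrho=1$, and with $\nu$ the image of Lebesgue measure under $Q$. Then use Lemma \ref{jac}.
\end{proof}

\begin{remark}[{\it The visibility lemma}]\label{vis}
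For Proposition \ref{test} we need a result which comes from the work of Guth \cite{Gu}, Zhang \cite{Zh} and Zorin-Kranich \cite{ZK} on endpoint Kakeya inequalities. We use the continuous form proved by Gressman \cite{Gr3}, and only the case of affine planes. {\it Let $\psi\ge0$ be an integrable Borel function on $\R^{2n}$ with bounded support. After changing $\psi$ on a null set, one can find a Borel family $H_\zeta$, $\zeta\in\R^{2n}$, of positive definite matrices of determinant one such that for every affine $n$-plane $\Pi$}
\begin{equation}\label{visineq}
\int_\Pi\psi(\zeta)^{1/2}\,d\operatorname{vol}_{H_\zeta}(\zeta)\le C_n\|\psi\|_1^{1/2}.
\end{equation}
Here $d\operatorname{vol}_{H_\zeta}$ is the $n$-dimensional area element of $\Pi$ at $\zeta$ for the inner product given by $H_\zeta$.
\end{remark}

\begin{proof}[Proof of Proposition \ref{test}]
By monotone convergence and homogeneity we may assume that $\psi$ has bounded support and $\|\psi\|_1=1$. Changing $\psi$ on a null set does not change $I(A)$. Let $H_\zeta$ be as in Remark \ref{vis}, and put
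\[
w_\zeta(A)=\det(Y^{\rm t}H_\zeta Y)^{-1/2},\qquad Y=\begin{pmatrix}A\\ I\end{pmatrix}.
\]
On the plane $\zeta=(x+A\xi,\xi)$ the area element in \eqref{visineq} is $w_\zeta(A)^{-1}d\xi$. By H\"older's inequality and \eqref{visineq},
\[
\Big(\int\psi^{\frac{s+1}{2s}}d\xi\Big)^s\le\Big(\int\frac{\psi^{1/2}}{w_\zeta(A)}\,d\xi\Big)^{s-1}\int\psi\,w_\zeta(A)^{s-1}d\xi\lc\int\psi\,w_\zeta(A)^{s-1}d\xi .
\]
Integrating in $x$ and applying Jensen's inequality, we get
\[
I(A)^\varrho\lc\int\psi(\zeta)\,w_\zeta(A)^{\varrho(s-1)}\,d\zeta .
\]
It remains to show that for each $\zeta$ there are $g,S$ with $w_\zeta(A)\le w_{g,S}(A)$ for all $A\in\Sym_n$.

By Williamson's normal form,
\[
H_\zeta=M^{\rm t}\begin{pmatrix}\Delta&0\\0&\Delta\end{pmatrix}M ,
\]
where $M$ is symplectic and $\Delta$ is positive and diagonal with $\det\Delta=1$. Write $MY=\binom{Y_1}{Y_2}$ and $\mathcal Y=Y_1+iY_2$. The columns of $MY$ span a Lagrangian plane, so $Y_1^{\rm t}Y_2$ is symmetric and $\mathcal Y^*\mathcal Y=(MY)^{\rm t}MY$. Moreover $Y^{\rm t}H_\zeta Y$ is the average of the Hermitian matrix $\mathcal Y^*\Delta\mathcal Y$ and its complex conjugate. By the concavity of $\log\det$,
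\[
\det(Y^{\rm t}H_\zeta Y)\ge\det(\mathcal Y^*\Delta\mathcal Y)=\det(\mathcal Y^*\mathcal Y)=\det\big((MY)^{\rm t}MY\big).
\]
By the Iwasawa decomposition there are $g,S$ such that
\[
|M(x,\xi)|^2=|g^{\rm t}(x-S\xi)|^2+|g^{-1}\xi|^2 .
\]
With these, the last determinant equals $w_{g,S}(A)^{-2}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{jac}]
We have $\ka(g^{\rm t}Qg)=|\det g|^{2/n}\ka(Q)$, so we may assume that $g=I$. Put $A(t)=Q(t)-S$ and $h(t)=(I+A(t)^2)^{-1/2}$, so that $w_{I,S}(Q(t))=\det h(t)$. Consider the map
\[
\mathcal C(t)=(A(t)-i)^{-1}
\]
from $\R^m$ to the complex matrices, regarded as a real Euclidean space. Its derivative at $t$ is $u\mapsto-\mathcal C\,Q(u)\,\mathcal C$. Since $\mathcal C$ is the product of $h$ and a unitary matrix commuting with $h$, the $m$-dimensional Jacobian $\mathcal J(t)$ of $\mathcal C$ equals that of the linear map $u\mapsto hQ(u)h$. A volume preserving change of $u$ makes all singular values of this map equal. Therefore
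\[
\mathcal J(t)\ge\ka(hQh)^m=(\det h(t))^{2\mu}\,\ka(Q)^m .
\]

It remains to show that $\int\mathcal J\,dt\le C(n,m)$. The Jacobian $\mathcal J$ is at most the sum of the quantities $|\det d(\pi\circ\mathcal C)|$, where $\pi$ runs over the projections to $m$ of the real coordinates. The components of $\pi\circ\mathcal C$ take values in $[-1,1]$ and are quotients of polynomials of degree at most $2n$. By B\'ezout's theorem, each point has at most $(2n)^m$ preimages at which $\det d(\pi\circ\mathcal C)\ne0$. The area formula gives $\int|\det d(\pi\circ\mathcal C)|\,dt\le(4n)^m$.
\end{proof}

\section{Proof of Theorem \ref{thmG} and Corollary \ref{corQ}}\label{secgauss}

\begin{proof}[Proof of Theorem \ref{thmG}]
Let $G$ be the Gaussian with $\Theta=(gg^{\rm t})^{-1}+iS$. Evaluating the Gaussian integral gives $\|U_AG\|_\infty^2=c_nw_{g,S}(A)$. Since $|U_AG|$ is a real Gaussian of unit $L^2$ norm, it follows that
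\begin{equation}\label{gauss}
\|U_AG\|_q=c_{n,q}\,w_{g,S}(A)^{\frac12-\frac1q}.
\end{equation}

For a Schwartz function $u$ with $\|u\|_2=1$ consider the Wigner function
\[
W_u(x,\xi)=\int u(x+\tfrac y2)\,\overline{u(x-\tfrac y2)}\,e^{-i\langle y,\xi\rangle}\,dy .
\]
It satisfies $\|W_u\|_2^2=(2\pi)^n$ and $W_{U_Au}(x,\xi)=W_u(x+A\xi,\xi)$; see \cite{Fo}. We apply the Hausdorff--Young inequality in $y$, as Lieb does in \cite{Li}, and obtain
\begin{align*}
\|U_Au\|_q^{2q}&=\iint|U_Au(x+\tfrac y2)|^q\,|U_Au(x-\tfrac y2)|^q\,dy\,dx\\
&\lc\int\Big(\int|W_u(x+A\xi,\xi)|^{q'}d\xi\Big)^{q-1}dx .
\end{align*}
The right side is $I(A)$ for $\psi=|W_u|^2$ and $s=q-1$. Apply Proposition \ref{test} with $\varrho=r/(2q)\ge1$. Since $\varrho(s-1)=r(\frac12-\frac1q)$, the assertion follows from \eqref{gauss} and a density argument.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corQ}]
(i) The relation between $r$ and $q$ says that $r(\frac12-\frac1q)=2\mu$. So $q\le2+2\mu$ is equivalent to $r\ge2q$. By Theorem \ref{thmG}, \eqref{gauss} and Lemma \ref{jac}, the best constant $C(Q)$ in \eqref{str} is $\lc\ka(Q)^{-m/r}$.

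Conversely, testing \eqref{str} on the standard Gaussian for $|t|\le1/\|Q\|$ gives $C(Q)\gtrsim\|Q\|^{-m/r}$. The constant $C(Q)$ is unchanged when $Q$ is replaced by $g^{\rm t}Q(h\,\cdot)g$ with $|\det g|=|\det h|=1$. Hence $C(Q)\gtrsim\ka(Q)^{-m/r}$, and $C(Q)=\infty$ if $\ka(Q)=0$.

(ii) The dual of \eqref{restr} is the $L^q(dx\,dt)$ estimate for $U_{Q(t)}u$ when $\widehat u$ is supported in a fixed ball. It suffices to treat the two exponents $4+4\mu$ and $2+8\mu$. The first follows from (i) with $q=2+2\mu$, $r=4+4\mu$, and Bernstein's inequality in $x$.

For $q=2+8\mu$ we use the method of \cite{Ch} and \cite{Mo1}. The multiplier $e^{i\langle Q(t)\xi,\xi\rangle/2-|\xi|^2/2}$ is bounded by $1$, and its kernel is $O(w_{I,0}(Q(t))^{1/2})$. So its $L^{q'}\to L^q$ norm is $O(w_{I,0}(Q(t))^{1/2-1/q})$. By Lemma \ref{jac} this function of $t$ belongs to $L^{q/2}(\R^m)$, because $(q-2)/4=2\mu$. Young's inequality in $t$ and the $TT^*$ argument complete the proof.
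\end{proof}

\end{document}
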